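# Measures on moduli space invariant under non-elementary subgroups of $SL(2,\mathbb R)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a stratum of translation surfaces and let $\Gamma$ be a Zariski dense subgroup of $SL(2,\mathbb R)$, for instance a thin subgroup of $SL(2,\mathbb Z)$. We prove that every ergodic $\Gamma$-invariant probability measure on $X$ is either $SL(2,\mathbb R)$-invariant, hence affine, or is the volume on finitely many closed linear submanifolds of leaves of the rel foliation. These measures form a countable compact set. It follows that orbits of thin groups on square-tiled surfaces equidistribute unless they stay in one of these loci.

Transversally to the $SL(2,\mathbb R)$-orbits, the usual exponential drift is replaced by an entropy computation and a Jacobian computation.

## 1. Introduction

### 1.1. Statement of the main results

Let $G=SL(2,\mathbb R)$, let $S$ be a closed oriented surface, and let $\Sigma\subset S$ be finite and non-empty. Denote by $X$ a stratum of translation surfaces of area one with prescribed cone angles at $\Sigma$. We pass to a finite cover which is a manifold and on which the points of $\Sigma$ are labelled. All our results descend to the stratum itself.

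Put $H=H^1(S,\Sigma;\mathbb R)$. Let $p:H\to H^1(S;\mathbb R)$ be the natural map, and let $\langle\cdot,\cdot\rangle$ be the pull-back of the intersection form. In period coordinates, a point of $X$ is a pair $x=(a,b)\in H\times H=\mathbb R^2\otimes H$ with $\langle a,b\rangle=1$, and $G$ acts on the factor $\mathbb R^2$.

**Definition 1.1.** A subgroup of $G$ is *non-elementary* if it contains two hyperbolic matrices without a common eigenline. Equivalently, it is Zariski dense.

The monodromy on $\ker p$ is trivial. Thus each subspace $V\subset\ker p$ defines a foliation of $X$ with plaques $x+\mathbb R^2\otimes V$. We call its leaves *$V$-leaves*; for $V=\ker p$ they are the *rel leaves*. A Lebesgue measure on $\mathbb R^2\otimes V$ gives them a volume, which $G$ preserves.

**Definition 1.2.** A probability measure is *rel-linear* for $\Gamma$ if, for some $V\subset \ker p$, it is the normalized volume on finitely many closed $V$-leaves of finite volume which $\Gamma$ permutes transitively.

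For $V=0$ these are the uniform measures on finite orbits. Other examples come from moving marked points on a Veech surface, or branch points of a cover of the square torus.

**Standing assumptions.**

- (A1) $\Gamma$ is a non-elementary subgroup of $G$.
- (A2) $\nu$ is an ergodic $\Gamma$-invariant Borel probability measure on $X$.

Nothing is assumed about the entropy of $\nu$, its decay in the cusps, the critical exponent of $\Gamma$, or the traces of its elements.

**Theorem 1.3.** *Either $\nu$ is $G$-invariant, and hence is the affine measure of an affine invariant submanifold, or $\nu$ is rel-linear.*

### 1.2. Limits of invariant measures

**Theorem 1.4.** *The set of ergodic $\Gamma$-invariant probability measures on $X$ is countable and weak-$*$ compact. If $\nu_n\to\nu$ in this set, then $\operatorname{supp}\nu_n\subset\operatorname{supp}\nu$ for all large $n$.*

**Corollary 1.5.** *A $\Gamma$-invariant probability measure giving zero mass to every rel leaf is $G$-invariant. In particular, every non-atomic $\Gamma$-invariant probability measure on $\mathcal H_1(2g-2)$ is $G$-invariant.*

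**Corollary 1.6.** *Let $\Gamma\subset SL(2,\mathbb Z)$ be non-elementary. Let $x_n$ be square-tiled surfaces, rescaled to area one, in a component $\mathcal C$ of $X$. Suppose that no rel leaf and no proper affine invariant submanifold of $\mathcal C$ contains $x_n$ for infinitely many $n$. Then the finite orbits $\Gamma x_n$ equidistribute for the Masur–Veech measure of $\mathcal C$.*

By [Mc], the hypothesis holds for any sequence of distinct square-tiled surfaces in $\mathcal H(2)$ with period lattice $\mathbb Z^2$.

*Proof of the corollaries assuming Theorems 1.3 and 1.4.* An invariant probability measure is a countable convex combination of ergodic ones. In Corollary 1.5 none of these can be rel-linear. In Corollary 1.6, every limit is an ergodic probability measure whose support contains $x_n$ for infinitely many $n$. The hypothesis leaves only the Masur–Veech measure. $\square$

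### 1.3. Earlier work

The $G$-invariant measures were classified by McMullen [Mc] in genus two and by Eskin–Mirzakhani [EMi] in general. On tori and homogeneous spaces, rigidity for Zariski dense groups is due to Bourgain–Furman–Lindenstrauss–Mozes [BFLM] and Benoist–Quint [BQ]. Versions for random diffeomorphisms appear in [BR], [BEFR1] and [BEFR2].

The paper [BEFR1] also classifies $G$-invariant measures on products of strata. By inducing the action, this covers the case where $\Gamma$ is a lattice commensurable with a Veech group. For groups of infinite covolume the induced measure is infinite, and that route is closed. Theorem 1.4 is modelled on [MS] and [EMM, Theorem 2.3].

Our starting point is the paper of Eskin–Matheus [EMat]. For a strongly irreducible cocycle over a measure preserved by a symmetric random walk, they prove the block conformality used in the drift argument of [EMi]. Theorem 1.3 determines all such measures on strata when the walk is non-elementary. Our proof needs no conformality, because drift is used only inside $G$-orbits.

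Several ideas are borrowed. Section 4 adapts the drift of [BQ]. Section 5 proves an entropy form of the asymptotic product structure of Barreira–Pesin–Schmeling [BPS], using a partition of Mañé [Ma]. Section 6 contains a sum-product argument in the spirit of Bourgain [Bo] and Hochman [Ho], followed by the convexity argument of Ledrappier–Young [LY].

We treat invariant measures only. Stationary measures and arbitrary orbit closures are not classified here.

## 2. Strata and entropy

Write $g_t=\operatorname{diag}(e^t,e^{-t})$ and $u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix}$, and let $P$ be the group they generate. Let $r_\psi$ denote the rotations.

### 2.1. A norm of Avila, Gouëzel and Yoccoz

For $w$ in $\mathbb R^2\otimes H$ or in $H$, put
$$\|w\|_x=\sup_s |w(s)|/|x(s)|,$$
where $s$ runs over the saddle connections of $x$. On the space of surfaces of arbitrary area this defines a complete Finsler metric $d$ [AGY, §2.2]. Along a path of length $\ell$, the norm of a parallel vector changes by a factor at most $e^\ell$ [AG, §5].

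Hence, if $\|w\|_x\le 1/2$, the straight path from $x$ with velocity $w$ exists up to time one, and the norms along it agree with $\|\cdot\|_x$ up to a factor $2$. We denote its endpoint by $x+w$. From the definition,
$$g(x+w)=gx+gw,\qquad \|gw\|_{gx}\le\|g\|^2\|w\|_x. \tag{2.1}$$
For $w=(v,0)$, the function $t\mapsto\|g_tw\|_{g_tx}$ is non-decreasing. By (2.1), Oseledets' theorem applies to every invariant probability measure that we consider.

### 2.2. Results that we quote

**(F1)** [Fo] For any $g_t$-invariant probability measure, the Kontsevich–Zorich cocycle on $H$ has exponent $1$ on $\mathbb Rb$, exponent $-1$ on $\mathbb Ra$, and exponents in $(-1,1)$ on $\{a,b\}^\perp$. The exponents on $\ker p$ vanish.

**(F2)** [EMi], [EMM, §2] Every $G$-orbit closure is an affine invariant submanifold $\mathcal M$, and there are countably many of these. The ergodic $G$-invariant probability measures are their affine measures $\nu_{\mathcal M}$. The complement $\mathcal M^\circ$ of the self-intersection locus is open in $\mathcal M$, invariant and conull. It is locally the set $\{\langle a,b\rangle=1\}\subset W\times W$, for a flat subbundle $W\subset H$, and there $\nu_{\mathcal M}$ is proportional to $da\,db/d\langle a,b\rangle$. If $\overline{Gx}=\mathcal M$, then
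$$\frac1{2\pi T}\int_0^T\!\!\int_0^{2\pi}\delta_{g_tr_\psi x}\,d\psi\,dt\longrightarrow\nu_{\mathcal M}.$$

**(F3)** The bundle $p(W)$ is symplectic [AEM] and has no zero exponent for $\nu_{\mathcal M}$ [Fi, Corollary 1.7]. Let $W_0$ be the symplectic complement of $pa,pb$ in $p(W)$. The algebraic hull of the $G$-cocycle $W_0$ is $Sp(W_0)$ [EFW, Theorem 1.2].

**(F4)** [BEW, main theorem] Consider a log-integrable linear cocycle over an ergodic probability-preserving $G$-action, with no proper non-zero measurable invariant subbundle. Every $P$-invariant lift of the base measure to the projective bundle is carried by the top Oseledets space of $g_t$.

**(F5)** [Le] Let $\Phi$ be an invertible probability-preserving map. Let $\mathcal B$ be a $\sigma$-algebra with $\Phi^{-1}\mathcal B\subset\mathcal B$ whose iterates generate. Suppose that a $\mathcal B$-measurable log-integrable linear cocycle has a single exponent. Then every invariant lift of the base measure to the projective bundle has $\mathcal B$-measurable conditional measures.

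**(F6)** [Li], extending [BD]. Let $\eta$ be the stationary measure on $\mathbb P^1(\mathbb R)$ of a finitely supported Zariski dense measure on $G$. There is $\epsilon_1>0$ such that
$$\int e^{i\zeta f}\,d\eta=O_f\big((1+|\zeta|)^{-\epsilon_1}\big)$$
for every real $C^2$ function $f$ with $f'\neq0$ on $\operatorname{supp}\eta$.

### 2.3. Entropy at small scales

We write $\mathsf H$ for Shannon entropy and $\mathsf I$ for mutual information. For a bounded random vector $Y$, let $[Y]_N$ be the cube containing $Y$ in a fixed grid of side $e^{-N}$. We use three elementary facts.

- **(E1)** An event of probability $\epsilon$ can be discarded in an estimate for a conditional entropy of $[Y]_N$, at the cost of $O(\epsilon N)+O(1)$.
- **(E2)** If the law of $Z$ given $\mathcal A$ is almost surely purely atomic, then $\mathsf I([Y]_N;Z\mid\mathcal A)=o(N)$. To see this, enumerate the atoms, keep finitely many, and apply (E1).
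- **(E3)** If a probability vector $q$ has all entries at most $\kappa$, then $\mathsf H(q')\ge-\log\kappa-D_{KL}(q'\|q)$ for every probability vector $q'$.

### 2.4. Spans

Let $\lambda$ be a finite measure on an affine space. Let $\lambda_0$ be its atomic part, let $\lambda_1$ be the restriction of $\lambda-\lambda_0$ to the union of the lines which it charges, and so on. Then $\lambda_j$ is carried by countably many affine subspaces of dimension $j$ and vanishes on subspaces of smaller dimension.

For $\lambda_j$-a.e. $x$, exactly one of these subspaces contains $x$. We call it the *span of $\lambda$ at $x$*. Spans are natural under affine isomorphisms, and do not change when $\lambda$ is restricted to a subset.

## 3. A random walk on $\Gamma$

Passing to a countable dense subgroup does not change the invariant measures, so we assume that $\Gamma$ is countable.

After conjugating $\Gamma$ and translating $\nu$, ping-pong gives small arcs $I_+,I_-\subset\mathbb P^1(\mathbb R)$ about the horizontal and vertical lines, and hyperbolic elements $\gamma_0,\gamma_1,\gamma_2\in\Gamma$, with the following properties:

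- the fixed points of $\gamma_0$ lie outside the closure of $I_+\cup I_-$;
- $\gamma_1,\gamma_2$ contract $I_+$ into disjoint subarcs, and their inverses do the same to $I_-$;
- $\gamma_1,\gamma_2$ multiply the first coordinate of each vector with direction in $I_+$ by a factor greater than $2$.

Let $\Omega=\{1,2\}^{\mathbb Z}$, with the uniform Bernoulli measure and the shift $\sigma$. Let $\mathbf m$ be the product of this measure with $\nu$. It is preserved by
$$T(\omega,x)=(\sigma\omega,\gamma_{\omega_0}x).$$
By Kakutani's random ergodic theorem, $T$-invariant functions depend only on $x$. We write $x_j$ and $w_j$ for the images at time $j\in\mathbb Z$ of a point $x$ and of a tangent vector $w$.

The walk has an expanding direction $\mathbf e_+=(1,-\varphi)$ in $I_+$ and a contracting direction $\mathbf e_-=(-\theta,1)$ in $I_-$. The slope $\varphi$ codes the past of $\omega$ and $\theta$ codes its future, so they are independent. Their laws satisfy (F6), and give mass $O(r^{c})$ to intervals of length $r$, for some $c>0$. Put
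$$\alpha=a+\theta b,\qquad \beta=b+\varphi a,\qquad\text{so that}\qquad x=\frac{\mathbf e_+\otimes\alpha+\mathbf e_-\otimes\beta}{1-\theta\varphi}.$$

Let $h(\omega)\in G$ have columns $\mathbf e_+$ and $\mathbf e_-/(1-\theta\varphi)$. Then $h(\sigma\omega)^{-1}\gamma_{\omega_0}h(\omega)=g_{t(\omega)}$, with $t$ bounded and $t\ge\log 2$. Thus $h(\omega)^{-1}x$ moves by the Teichmüller flow, and the suspension of $\mathbf m$ maps to a $g_t$-invariant probability measure. By (F1), the expanding, neutral and contracting Oseledets spaces of $T$ in $\mathbb R^2\otimes H$ are
$$\mathbf e_+\otimes\beta^\perp,\qquad \mathbb R(\mathbf e_+\otimes\alpha)\oplus\mathbb R(\mathbf e_-\otimes\beta),\qquad \mathbf e_-\otimes\alpha^\perp. \tag{3.1}$$
Put $h_\tau(\omega)=h(\omega)g_\tau h(\omega)^{-1}$. The neutral space meets $TX$ in the line tangent to $\tau\mapsto h_\tau(\omega) x$.

**Lemma 3.1.** *Let $W$ be either a fixed subspace of $\ker p$, over $X$, or the bundle of (F2), over $\mathcal M^\circ$. Let $\mathcal N$ be the image of $TX$ in $\mathbb R^2\otimes(H/W)$. Then $\mathbb P(\mathcal N)$ carries no $\Gamma$-invariant probability measure.*

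*Proof.* The product of such a measure with the Bernoulli measure would be $T$-invariant, hence carried by the union of the Oseledets spaces. A given line of $\mathcal N$ lies in $\mathbf e_+\otimes(H/W)$ for at most one $\varphi$, and in $\mathbf e_-\otimes(H/W)$ for at most one $\theta$. In the second case the neutral line maps to zero. In the first case its image determines $(\theta,\varphi)$, because $a$ and $b$ are independent modulo $W$. So a given line lies in an Oseledets space with probability zero. $\square$

By §2.1 there is $C_0\geq1$ with $\|w_{-j}\|\le C_0\|w\|$ for $w\in\mathbf e_+\otimes H$ and $j\ge0$. A *box* is the intersection $Q$ of $X$ with a small relatively compact Euclidean ball in a period chart, such that, for some small $\epsilon_0>0$:

- if $x\in Q$ and $\|w\|_x\le\epsilon_0$, then $x+w$ stays in the chart;
- any $x,x'\in Q$ satisfy $\|x'-x\|_x\le\epsilon_0/C_0$;
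- the $r$-neighbourhood of $\partial Q$ has $\nu$-measure $O(r)$.

Almost every sufficiently small radius works, so countably many boxes cover $X$.

**Definition 3.2.** The measure $\nu$ is *transverse* if there are a compact set $K$ with $\nu(K)>0$ and a neighbourhood $B$ of $1\in G$ such that
$$gK\cap K=\emptyset\qquad\text{for all }g\in B\setminus\{1\}. \tag{3.2}$$

**Definition 3.3.** Let $\operatorname{Gr}$ be the bundle of pairs $(x,V)$, where $V$ is a subspace of $H$. A measure on $\operatorname{Gr}$ is *leafwise Lebesgue* if, in each period chart, its conditional measures given $V$ are locally invariant under translations by $\mathbb R^2\otimes V$.

Let $\Pi_V$ be the orthogonal projection onto $V$. The condition says that $\partial_{e\otimes\Pi_Vv}f$ has integral zero for all $e\in\mathbb R^2$, all $v\in H$ and all test functions $f(x,V)$. It is therefore enough to check it for two independent vectors $e$. It is preserved by $G$, by averaging and by weak limits. Since the area is constant on $X$, it forces $V$ to be isotropic and orthogonal to $a$ and $b$.

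Theorem 1.3 will follow from four propositions.

**Proposition 3.4.** *If $\nu$ is not transverse, then it is $G$-invariant.*

**Proposition 3.5.** *Let $\nu$ be transverse, and let $E$ be a subset of positive measure of a box. Let $x$ have law $\nu|_E/\nu(E)$ and be independent of $\omega$. Then*
$$\mathsf I([\alpha]_N;\beta\mid\omega)=o(N),\qquad \mathsf I([\beta]_N;\alpha\mid\omega)=o(N).$$

**Proposition 3.6.** *Let $\nu$ be transverse. There is a measurable field of subspaces $V(x)\subset H$ such that:*

(a) *in every box and for a.e. $(\omega,x)$, the conditional measures of $\nu$ given $\beta$ and given $\alpha$ have spans $x+\mathbf e_+\otimes V(x)$ and $x+\mathbf e_-\otimes V(x)$ at $x$;*

(b) *the image $\hat\nu$ of $\nu$ under $x\mapsto(x,V(x))$ is leafwise Lebesgue.*

**Proposition 3.7.** *For every leafwise Lebesgue probability measure on $\operatorname{Gr}$, one has $V\subset\ker p$ almost surely.*

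The last statement does not involve $\Gamma$.

## 4. Proof of Proposition 3.4

### 4.1. A semiflow

For $y\in\mathbb R^2$ with positive first coordinate, let $k(y)\in G$ be lower triangular with first column $y$. Put $u^y_r=k(y)u_rk(y)^{-1}$. Then $\gamma u_r^y\gamma^{-1}=u_r^{\gamma y}$ and $u_r^{cy}=u^y_{c^2r}$.

The number $\ell(\omega)=t(\sigma^{-1}\omega)$ depends only on the past. Give the set
$$\mathcal Y=\{e^s\mathbf e_+(\omega):0\le s<\ell(\omega)\}$$
the normalized measure $ds\,d\omega$. Define a semiflow $S_t$ on $\mathcal Y\times X$ as follows. It multiplies $y$ by $e^t$, and whenever $s$ reaches $\ell(\omega)$ it applies $\gamma_{\omega_{-1}}^{-1}$ to both $y$ and $x$. This is a suspension of the backward walk, so it preserves the product probability measure.

We have $S_t(y,x)=(y_0,\mathsf w^{-1}x)$, where $\mathsf w$ is a positive word in $\gamma_1,\gamma_2$ depending only on $y$ and $t$. The fibre of $S_t$ through $(y,x)$ consists of the points
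$$(\gamma y,\gamma x),\qquad\gamma=\mathsf w'\mathsf w^{-1},\qquad e^{-t}\mathsf w'y_0\in\mathcal Y, \tag{4.1}$$
where the positive word $\mathsf w'$ has conditional probability $2^{-|\mathsf w'|}$.

The matrix $k(\gamma y)^{-1}\mathsf w'k(y_0)$ has the form $g_tu_{\varrho(\mathsf w')}$. Hence
$$k(\gamma y)^{-1}\gamma\,k(y)=u_r,\qquad r=e^{2t}\big(\varrho(\mathsf w')-\varrho(\mathsf w)\big). \tag{4.2}$$
The vector $k(y_0)(-\varrho(\mathsf w'),1)$ is parallel to $\mathsf w'^{-1}(0,1)$. So $\varrho(\mathsf w')$ is a bounded, uniformly bi-Lipschitz function of the latter direction. As $t\to\infty$, the law of this direction tends to the non-atomic law of $\mathbf e_-$, uniformly in $y_0$.

Let $f(y,x)$ be the leafwise measure of $\nu$ at $x$ along $u^y_r$. It is a Radon measure on $\mathbb R$, defined up to a scalar; see [EL, §6]. On a conull set, $f(y,u^y_rx)$ is the translate of $f(y,x)$ by $-r$. By invariance of $\nu$, the measure $f$ is the dilate of $f\circ S_t$ by $e^{2t}$. In particular, on a conull set, $f$ is constant on the fibres (4.1) for all integers $t$.

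### 4.2. The drift

Let $A$ be any compact subset of these conull sets, of measure greater than $9/10$, on which $f$ is continuous. We claim that $A$ contains a point at which $f$ is proportional to a non-trivial translate of itself.

Let $A^*$ be the set of points of $A$ whose $S_t$-fibre gives conditional mass greater than $3/4$ to $A$, for every integer $t\geq0$. By Doob's maximal inequality, $A^*$ has measure greater than $1/2$. By Fubini and Cauchy–Schwarz, there are non-parallel $y,\tilde y$ whose slices satisfy $\nu(A^*_y\cap A^*_{\tilde y})>0$.

Since $\nu$ is not transverse, this intersection contains pairs $x,gx$ with $g\ne1$ tending to $1$. The groups $u^y_{\mathbb R}$ and $u^{\tilde y}_{\mathbb R}$ meet trivially, so we may assume that $g\notin u^y_{\mathbb R}$ along the sequence. Write $k(y)^{-1}gk(y)=(g_{ij})$. Then $(g_{22}-g_{11},g_{21})\ne0$, and we can choose integers $t\to\infty$ with
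$$1\le\max\big(e^{2t}|g_{22}-g_{11}|,\;e^{4t}|g_{21}|\big)\le e^4.$$
For $\gamma$ as in (4.1), formula (4.2) gives
$$k(\gamma y)^{-1}\gamma g\gamma^{-1}k(\gamma y)=\begin{pmatrix}g_{11}+rg_{21}&g_{12}+r(g_{22}-g_{11})-r^2g_{21}\\ g_{21}&g_{22}-rg_{21}\end{pmatrix}.$$
The diagonal entries tend to $1$ and the lower left entry tends to $0$. The upper right entry is a quadratic polynomial in $\varrho(\mathsf w')$ whose norm is bounded above and below. So, for a fixed $c>0$, it has modulus at least $c$ with probability greater than $1/2$.

With probability greater than $1/2$, both $(\gamma y,\gamma x)$ and $(\gamma y,\gamma gx)$ lie in $A$. Choose $\gamma$ with both properties. The values of $f$ at these two points are $f(y,x)$ and $f(y,gx)$, which approach each other. In the limit we obtain points $(y',x')$ and $(y',u^{y'}_{r'}x')$ of $A$, with $r'\neq0$, at which $f$ agrees. This proves the claim.

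Since $A$ was arbitrary, the closed group of translations preserving $f$ up to a scalar is non-trivial on a set of positive measure. The semiflow rescales this group, so by Poincaré recurrence it equals $\mathbb R$ there. Then $f=e^{\kappa r}dr$, and recurrence also forces $\kappa=0$.

The set where $f$ is Lebesgue is $S_t$-invariant. By Kakutani's theorem it has the form $\mathcal Y\times X'$ with $\nu(X')>0$. Thus $\nu|_{X'}$ is invariant under $u^y_{\mathbb R}$ for a.e. $y$, hence under $G$. Ergodicity gives $\nu(X')=1$. $\square$

## 5. Proof of Proposition 3.5

### 5.1. A partition of Mañé

Let $Q\supset E$ be the box, and let $\Lambda=\max(\|\gamma_1\|,\|\gamma_2\|)^2$. Let $R$ be the first return time to $\Omega\times Q$. Define a partition $\mathcal P$ of $\Omega\times X$ as follows. One atom is the complement of $\Omega\times Q$. On $\Omega\times Q$, we record $R$ and the cube containing $x$ in a grid of side $c_0\Lambda^{-R}$, where $c_0$ is a small constant. Since $R$ is integrable, $\mathcal P$ has finite entropy.

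Let $\mathcal P_n^+$ and $\mathcal P_n^-$ be the itineraries at times $0,\dots,n-1$ and $-n,\dots,-1$. We omit $n$ when it is infinite. By stationarity and the chain rule,
$$\mathsf I(\mathcal P_n^+;\mathcal P^-\mid\omega)=\sum_{j<n}\big(\mathsf H(\mathcal P\mid\mathcal P_j^-,\omega)-\mathsf H(\mathcal P\mid\mathcal P^-,\omega)\big),$$
and the summands tend to zero. The same holds with time reversed. So
$$\mathsf I(\mathcal P_n^+;\mathcal P^-\mid\omega)=o(n),\qquad \mathsf I(\mathcal P_n^-;\mathcal P^+\mid\omega)=o(n). \tag{5.1}$$
Conditioning on the event $x\in E$ turns a mutual information $\mathsf I$ into at most $(\mathsf I+\log2)/\nu(E)$. Hence (5.1) persists. All entropies below are taken under this conditioning.

Let $x$ and $x'=x+w$ lie in $Q$, and use the same $\omega$ for both. If they have the same $\mathcal P^+_n$, then
$$x'_j=x_j+w_j,\qquad\|w_j\|_{x_j}\le\epsilon_0 \tag{5.2}$$
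for $0\le j\le n$. Indeed, the size of the cubes and (2.1) give (5.2) up to the next return. At that time $w_j$ is again the difference of periods in the box, and we repeat. Likewise, if the two points have the same $\mathcal P_n^-$, then (5.2) holds for $-n'\le j\le0$, where $-n'$ is the first visit to $Q$ in $[-n,0]$. Almost surely $n'/n\to1$.

### 5.2. The neutral direction

**Lemma 5.1.** *For every $\delta>0$, (3.2) holds for some $B$ and some compact $K$ with $\nu(K)>1-\delta$.*

*Proof.* By ergodicity, a finite union $K'$ of $\Gamma$-translates of the original set has measure greater than $1-\delta$. For each translate and each $x$, the set of $g$ sending $x$ into that translate is uniformly discrete. So for each $x\in K'$ there is a punctured ball about $1$ on which $gx\notin K'$. Take a compact subset of $K'$ on which the radius is bounded below. $\square$

**Lemma 5.2.** *The law of $\alpha$ given $(\omega,\mathcal P^+)$ is purely atomic. So is the law of $\beta$ given $(\omega,\mathcal P^-)$.*

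*Proof.* Take $K$ from Lemma 5.1. Let $Z_\delta$ be the set of Oseledets regular points whose forward orbit visits $K$ with frequency greater than $1/2$. By the ergodic theorem, $\mathbf m(Z_\delta)\ge1-2\delta$.

Suppose that $(\omega,x)$ and $(\omega,x')$ lie in $Z_\delta\cap(\Omega\times Q)$ and have the same $\mathcal P^+$. By (5.2), the vector $x'-x$ has no expanding component. So (3.1) gives $\alpha(x')=e^\tau\alpha(x)$ with $\tau$ small.

The points $x'$ and $h_\tau(\omega) x$ have the same $\alpha$ and the same area. They therefore differ by a vector in the contracting space $\mathbf e_-\otimes\alpha^\perp$. Thus
$$d\big(x'_j,\,h_\tau(\sigma^j\omega)x_j\big)\to0.$$
Infinitely often both $x_j$ and $x_j'$ lie in $K$. By compactness and (3.2), either $\tau=0$ or $|\tau|\ge c(\delta)>0$.

So $\alpha$ takes finitely many values on the part of each atom lying in $Z_\delta$. Now let $\delta\to0$. For $\beta$, use negative times. $\square$

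**Lemma 5.3.** *For every $\epsilon>0$ there is $C$ such that, for $N$ large and $n=\lceil CN\rceil$,*
$$\mathsf H([x]_N\mid\omega,\mathcal P_n^+,\mathcal P_n^-)\le\epsilon N.$$

*Proof.* Fix a small $\delta>0$. By (5.2) and Oseledets' theorem, there is $c>0$ such that the following holds for large $n$, with probability at least $1-\delta$: for every $x'$ in the atom of $(\omega,x)$, the vector $x'-x$ is within $e^{-cn}$ of the neutral space. Call such points *good*.

Put $\chi=\log|\alpha|$. Since the areas are equal, a good point $x$ and a point $x'$ in its atom satisfy
$$d(x',h_\tau(\omega)x)=O(e^{-cn}),\qquad\tau=\chi(x')-\chi(x). \tag{5.3}$$
Take $C=2/c$. By (E1), it suffices to bound the entropy of $[\chi]_N$ given the atom.

Choose $K$ and $B$ as in Lemma 5.1, with $\nu(K)>1-\delta\nu(E)$. Let $\Lambda_0$ be the square of the spectral radius of $\gamma_0$. The fixed points of $\gamma_0$ avoid $I_\pm$. Hence $\operatorname{Ad}(\gamma_0^j)$ multiplies the norm of the generator of $h_\tau(\omega)$ by a factor comparable to $\Lambda_0^j$, uniformly in $\omega$.

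Fix a large integer $L$. For a small constant $c_1$, put $\tau_i=c_1\Lambda_0^{-iL}$. If $j=iL$ and $\tau_{i+1}\le|\tau|\le\tau_i$, then $\gamma_0^jh_\tau(\omega)\gamma_0^{-j}$ lies in a compact subset of $B\setminus\{1\}$ which is independent of $i$ and $\omega$. It therefore moves $K$ a definite distance away from $K$.

On the other hand, as long as $\tau_i\ge e^{-N}$, (2.1) and (5.3) give
$$d(\gamma_0^jx',\,\gamma_0^jh_\tau(\omega) x)=O(e^{-N}).$$
So, among the good points of one atom with $\gamma_0^jx\in K$, values of $\chi$ that are within $\tau_i$ of each other are in fact within $\tau_{i+1}$.

The remaining points have probability at most $2\delta$, because $\gamma_0$ preserves $\nu$. Thus refining $\chi$ from scale $\tau_i$ to scale $\tau_{i+1}$ adds conditional entropy at most $\log 6+2\delta L\log\Lambda_0+O(\delta)$. Summing over $i$ gives $O(N/L)+2\delta N$, up to a constant independent of $N$. Take $\delta$ small and $L$ large. $\square$

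### 5.3. End of the proof

Everything below is conditioned on $\omega$. By Lemma 5.2 and (E2), $\mathsf H([\alpha]_N\mid\mathcal P^+)=o(N)$. With Lemma 5.3 and (5.1), this gives
$$\mathsf H([\alpha]_N\mid\mathcal P_n^+)\le \mathsf I([\alpha]_N;\mathcal P^+\mid\mathcal P_n^+)+o(N)\le\mathsf I(\mathcal P_n^-;\mathcal P^+)+\epsilon N+o(N)=\epsilon N+o(N).$$
Applying Lemma 5.2 and (E2) to $\beta$, we get
$$\mathsf I([\alpha]_N;\beta)\le\mathsf I([\alpha]_N;\mathcal P^-)+o(N)\le\mathsf I(\mathcal P_n^+;\mathcal P^-)+\epsilon N+o(N)=\epsilon N+o(N).$$
As $\epsilon$ is arbitrary, the first estimate of Proposition 3.5 follows. The second is symmetric. $\square$

## 6. Proof of Proposition 3.6

In a box, write the spans at $x$ of the conditional measures of $\nu$ given $\beta$ and given $\alpha$ as
$$x+\mathbf e_+\otimes V^+(\varphi,x)\qquad\text{and}\qquad x+\mathbf e_-\otimes V^-(\theta,x).$$
By §2.4, the spaces $V^\pm$ do not depend on the box and are $T$-equivariant. Their dimensions $k_\pm$ therefore depend only on $x$.

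Let $E$ be the part of a box $Q$ on which $k_+$ and $k_-$ take given values. Assume $\nu(E)>0$, and put $\rho=\nu|_E/\nu(E)$.

### 6.1. A chain of stable moves

Let $x$ have law $\rho$, and put $\mathsf h_N=\mathsf H([a]_N\mid[\beta]_N,\varphi)$. Since $\alpha=(1-\theta\varphi)a+\theta\beta$, Proposition 3.5 gives
$$\mathsf h_N\le\mathsf H([\alpha]_N\mid\omega)+O(1)=\mathsf H([a]_N\mid\beta,\varphi)+o(N)\le k_+N+o(N). \tag{6.1}$$
The last step uses (E2) to condition on the span.

**Lemma 6.1.** *We have $\mathsf h_N\ge k_-N-o(N)$.*

*Proof.* Put $k=k_-$; we may assume $k\geq1$. Choose $\varphi$, a point $x^0$ with law $\rho$, and copies $\Theta=(\theta_1,\dots,\theta_m)$ of $\theta$, all independently. Inductively, choose $x^j=(a^j,b^j)$ according to the conditional measure of $\rho$ on the fibre of $a+\theta_jb$ through $x^{j-1}$. Given $(\varphi,\Theta)$, every $x^j$ has law $\rho$.

Put $\beta^j=b^j+\varphi a^j$ and $Y_j=\beta^j-\beta^{j-1}$. Then
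$$a^m=a^0-\sum_{j=1}^ms_jY_j,\qquad s_j=\frac{\theta_j}{1-\theta_j\varphi}. \tag{6.2}$$

Let $\mathbf B=([\beta^1]_N,\dots,[\beta^m]_N)$. The Markov property and Proposition 3.5 give
$$\mathsf H([\beta^j]_N\mid\varphi,\Theta,x^0,\dots,x^{j-1})=\mathsf H([\beta]_N\mid\alpha,\omega)=\mathsf H([\beta^j]_N\mid\varphi)-o(N).$$
Summing over $j$, we obtain
$$\mathsf I(\mathbf B;\,\Theta,x^0\mid\varphi)=o(N). \tag{6.3}$$
So the law of $\Theta$ given $(\varphi,x^0,\mathbf B)$ has mean relative entropy $o(N)$ with respect to its original product law.

The conditional measures used in the chain vanish on affine subspaces of dimension less than $k$. Hence any $k$ consecutive vectors $Y_j$ are almost surely linearly independent. The same is true of their images under a generic fixed linear map $\pi:H\to\mathbb R^k$.

Take $m=lk$ with $l\epsilon_1>k$, and divide the indices into $l$ consecutive blocks. The data $(\varphi,x^0,\mathbf B)$ determine vectors $\hat Y_j=Y_j+O(e^{-N})$. Given $\epsilon>0$, there is $\delta>0$ such that, for large $N$ and with probability at least $1-\epsilon$, the vectors $\pi\hat Y_j$ of every block have determinant at least $\delta$ in modulus.

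Freeze such data, and let $\Theta$ have its product law. By (F6), the characteristic function of $\sum s_j\pi\hat Y_j$ at $\zeta\in\mathbb R^k$ is $O_{\varphi,\delta}((1+|\zeta|)^{-l\epsilon_1})$. This is integrable, so the sum has a density bounded independently of $N$.

By (E3), (6.2) and (6.3),
$$\mathsf h_N=\mathsf H([a^m]_N\mid[\beta^m]_N,\varphi)\ge\mathsf H([a^m]_N\mid\varphi,x^0,\mathbf B)\ge(1-2\epsilon)kN-o(N).\qquad\square$$

Thus $k_-\le k_+$. Exchanging $(a,\theta,\alpha)$ with $(b,\varphi,\beta)$ gives the opposite inequality. Let $k$ be the common value. Then (6.1) yields
$$\mathsf h_N=kN+o(N),\qquad\mathsf H([a]_N\mid\beta,\varphi)=kN+o(N). \tag{6.4}$$

### 6.2. Proof of Proposition 3.6(a)

Run the chain with $m=1$. Let $L$ be the span $x^0+\mathbf e_+\otimes V^+(\varphi,x^0)$. Let $\Pi$ be the orthogonal projection of $H$ with kernel $V^+(\varphi,x^0)$. Let $\mathcal A$ be generated by $\varphi$, $L$ and $[\beta^1]_N$.

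Both $\beta^0$ and $\Pi a^0$ are $\mathcal A$-measurable. By (6.2), $\mathcal A$ and $\theta_1$ determine $a^1-a^0$ and $\Pi a^1$ up to $O(e^{-N})$. Therefore
$$\mathsf h_N\ge\mathsf H([a^1]_N\mid\mathcal A)\ge\mathsf H([\Pi a^1]_N\mid\mathcal A)+\mathsf H([a^0]_N\mid\mathcal A,\theta_1)-O(1).$$
The last entropy is $kN-o(N)$, by (6.4), (E2) and (6.3). It follows that
$$\mathsf H([\Pi a^1]_N\mid\varphi,x^0,[\beta^1]_N)=o(N).$$

Now $\Pi a^1=\Pi a^0-s_1\Pi Y_1$, and the law of $s_1$ gives mass $O(r^c)$ to intervals of length $r$. By (E3) and (6.3), the entropy just displayed is at least
$$cN\cdot\operatorname{Prob}(|\Pi Y_1|>\delta)-o(N)$$
for every $\delta>0$. So $Y_1\in V^+(\varphi,x^0)$ almost surely.

This means that $V^-(\theta,x)\subset V^+(\varphi,x)$. The dimensions agree, so the two spaces are equal. Since $\theta$ and $\varphi$ are independent, their common value $V(x)$ depends only on $x$. $\square$

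### 6.3. Proof of Proposition 3.6(b)

Assume $k\ge1$. For $z=(\omega,x)\in\Omega\times E$, consider the $k$-dimensional ball $D(z)=Q\cap(x+\mathbf e_+\otimes V(x))$. Put
$$\xi(z)=\{x'\in D(z):\ x'_{-j}\in Q\iff x_{-j}\in Q\ \text{ for all }j\ge1\}.$$
The ball $D(z)$ contracts exponentially in negative time. By Borel–Cantelli, $d(x_{-j},\partial Q)>j^{-2}$ for large $j$. So $\xi(z)$ contains a ball of $D(z)$ about $x$, of some radius $r(z)>0$.

Let $\Phi$ be the first return map to $\Omega\times Q$, and let $\xi_n(z)$ be the pull-back of $\xi(\Phi^nz)$ to time zero. By the definition of a box, $\xi_n(z)\subset\xi(z)$. The sets $\xi_n$ inside a given $\xi(z)$ are pairwise equal or disjoint and have interior, so there are countably many. Their diameters tend to zero almost surely.

Let $\nu_z$ be the conditional measure of $\mathbf m$ on the atom $\xi(z)$, and let $\operatorname{vol}_z$ be the normalized Lebesgue measure on it. Put
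$$\mathsf p_n=\nu_z(\xi_n(z)),\qquad \mathsf q_n=\operatorname{vol}_z(\xi_n(z)).$$
Both are multiplicative cocycles over $\Phi$, since the dynamics preserves $\mathbf m$ and is affine on atoms. The mean of $\mathsf q_1/\mathsf p_1$ is at most $1$. By the ergodic theorem, $\frac1n\log(\mathsf p_n/\mathsf q_n)$ converges to a limit $J\in(-\infty,\infty]$.

Suppose that $J>0$ with positive probability. Then there are $c,C>0$ such that, for all large $n$, with probability at least $c$,
$$\mathsf q_n\le e^{-cn}\mathsf p_n\qquad\text{and}\qquad\xi_n(z)\text{ contains the }e^{-Cn}\text{-ball about }x.$$
The second condition comes from (2.1), the linear growth of return times, and the stationarity of $r(\Phi^nz)$.

In a given atom $\xi$, the sets $\xi_n$ with $\mathsf q_n\le e^{-cn}\mathsf p_n$ have total volume at most $e^{-cn}$. With $N=Cn$, the above event therefore meets only $O(e^{kN-cn})$ cubes of side $e^{-N}$. Hence
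$$\mathsf H([a]_N\mid\omega,\xi)\le kN-c^2n+O(1).$$
Given $(\omega,\beta)$, the atom $\xi$ takes only countably many values. So this contradicts (6.4) and (E2).

Thus the mean of $\log(\mathsf p_1/\mathsf q_1)$ is at most $0$. The inequality $\log(\mathsf p_1/\mathsf q_1)\ge1-\mathsf q_1/\mathsf p_1$ now forces $\mathsf p_1=\mathsf q_1$. Then $\mathsf p_n=\mathsf q_n$ for all $n$, and $\nu_z=\operatorname{vol}_z$.

By recurrence and backward contraction, some backward image of $D(z)$ lies inside the atom $\xi$ of the corresponding point. So the conditional measure on all of $D(z)$ is Lebesgue. This says that $\hat\nu$ is locally invariant along $\mathbf e_+\otimes V$, for a.e. $\varphi$. Two values of $\varphi$ give (b). $\square$

## 7. Proof of Proposition 3.7

Suppose that $p(V)\ne0$ with positive probability for a leafwise Lebesgue measure $\lambda_0$.

A plaque $x+\mathbb R^2\otimes V$ either lies locally in a given affine invariant submanifold or meets it in a null set. By (F2), we may therefore restrict $\lambda_0$ so that $\overline{Gx}$ is almost surely a fixed $\mathcal M$. Then $V\subset W$ and $p(V)\subset W_0$. In particular $W_0\ne0$.

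Let $\lambda$ be a limit of the averages
$$\frac1{2\pi T}\int_0^T\!\!\int_0^{2\pi}g_tr_\psi\lambda_0\,d\psi\,dt. \tag{7.1}$$
It projects to $\nu_{\mathcal M}$, is leafwise Lebesgue, and satisfies $V\subset W$. It is $P$-invariant, because large circles approximate horocycles.

### 7.1. The limit measure

**Lemma 7.1.** *We have $\lambda\{p(V)\ne0\}>0$.*

*Proof.* On a set of positive $\lambda_0$-measure, choose measurably a unit vector $v\in V$ whose image $pv$ has quotient norm bounded below. Average the law of $(x,V,[v],[pv])$ as in (7.1), and pass to a further subsequence. The $(x,V)$-marginal of the limit is at most a multiple of $\lambda$.

By (F3) and (F4), in the limit $[pv]$ lies in the top Oseledets space of $W_0$, whose exponent is positive. The logarithmic growth of a vector under $g_1$ is a bounded continuous function. By telescoping, the mean of $\frac1T\log\|pv\|_{g_Tr_\psi x}$ has a positive limit. So the mean of $\frac1T\log\|v\|_{g_Tr_\psi x}$ has a positive limit as well.

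If $[v]$ lay in $\ker p$ almost surely in the limit, the same telescoping would make this last limit zero. $\square$

Put $F=V\oplus\mathbb Rb$. Then $V=F\cap a^\perp$.

**Lemma 7.2.** *In small period charts of $\mathcal M^\circ$, the conditional law of $F$ given $x=(a,b)$ depends only on $b$. It is unchanged when $b$ is rescaled.*

*Proof.* The dimension $j$ of $p(V)$ and the subspace $V\cap\ker p$ are $G$-invariant functions. After disintegrating $\lambda$, we may suppose that they are constant. The resulting measures still project to the $P$-ergodic measure $\nu_{\mathcal M}$. The case $j=0$ is clear, so let $j\ge1$.

Since $p(V)$ is isotropic, $\bigwedge^jp(V)$ is a line in the primitive part of $\bigwedge^jW_0$. This cocycle is irreducible by (F3). By (F4), $p(V)$ carries the $j$ largest exponents of $W_0$, and these are positive.

Let $\mathcal F_1\subset\mathcal F_2\subset\cdots$ be the flag of $W$ in which $\mathcal F_i$ is the sum of the $i$ fastest Oseledets spaces. The zero Oseledets space of $W$ is $W\cap\ker p$, by (F3). As $F$ is an invariant subbundle over $(\lambda,g_t)$, it is the sum of its intersections with the Oseledets spaces. So, for some $i$,
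$$F=F^+\oplus(V\cap\ker p),\qquad \mathcal F_{i-1}\subset F^+\subset\mathcal F_i.$$

Points of an unstable plaque $\{b=\text{const}\}$ stay close in negative time. Hence the flag is parallel along such plaques.

Construct the partition $\xi$ of §6.3 for $(g_1,\nu_{\mathcal M})$, using full unstable plaques. Its $\sigma$-algebra satisfies the hypotheses of (F5) for the backward return map. The return cocycle on $\mathcal F_i/\mathcal F_{i-1}$ is constant on atoms, is log-integrable, and has a single exponent. Apply (F5) to the appropriate exterior power. It shows that the law of $F^+/\mathcal F_{i-1}$ is constant on atoms. As at the end of §6.3, it is then constant on plaques.

The last assertion follows from invariance under $g_t$. $\square$

### 7.2. A comparison of Jacobians

Let $\kappa_b$ be the conditional law in Lemma 7.2, and let $d_0=\dim W$. Extend $\lambda$ off the area one locus by the scaling $(a,b)\mapsto(ra,b)$, with weight $r^{d_0-1}dr$ and with $F$ unchanged. On a product $O\times O'$ of small balls in $W$, the result is proportional to
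$$da\otimes\Xi,\qquad\text{where}\quad d\Xi(b,F)=db\,d\kappa_b(F).$$
By Lemma 7.1 we can choose the balls so that $\dim p(F)\ge2$ on a set of positive $\Xi$-measure.

Since $\lambda$ is leafwise Lebesgue, the extended measure is locally invariant under $b\mapsto b+v$ for $v\in F\cap a^\perp$. So for a.e. $a\in O$, the conditional measures of $\Xi$ given $F$ are locally invariant under the hyperplane $F\cap a^\perp$ of $F$.

The measure $\Xi$ does not depend on $a$. Let $a$ run over a countable dense set of admissible values. If $\dim p(F)\ge2$, the resulting hyperplanes span $F$, because $p(W)$ is symplectic. For such $F$, the conditional measure of $\Xi$ is therefore Lebesgue measure on $F\cap O'$.

Let $f(b,F)\geq0$ be smooth and compactly supported in $b$, with $\int f\,d\Xi>0$. Take it supported on subspaces $F$ of one dimension $d_1$, with $\dim p(F)\ge2$. The radial vector field is tangent to $F$, since $b\in F$. Integrating by parts along $F$ gives
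$$\int b\cdot\nabla_bf\,d\Xi=-d_1\int f\,d\Xi.$$
Since $\kappa_b$ is scale invariant, we can also integrate by parts in $W$. This gives
$$\int b\cdot\nabla_bf\,d\Xi=-d_0\int f\,d\Xi.$$
Thus $d_1=d_0$, that is, $F=W$. But $F\subset b^\perp$, while $a\in W$ and $\langle a,b\rangle\ne0$. This contradiction proves the proposition. $\square$

## 8. Proof of Theorem 1.3

By Proposition 3.4 and (F2), we may assume that $\nu$ is transverse. Propositions 3.6 and 3.7 then give a field $V(x)\subset\ker p$.

### 8.1. The field is constant

Let $\gamma\in\Gamma$. The measure $\gamma\hat\nu$ is leafwise Lebesgue, and is the lift of $\nu$ by the field $V(\gamma^{-1}x)$. So, in a box, the conditional measures of $\nu$ given $\beta$ are mixtures of Lebesgue measures on the plaques $x+\mathbf e_+\otimes V(\gamma^{-1}x)$.

Each of these conditional measures has only countably many spans. Hence, for a.e. $x$, the span at $x$ meets the plaque through $x$ in positive Lebesgue measure, and so contains it. Thus $V(\gamma^{-1}x)\subset V(x)$ for all $\gamma$. By ergodicity, $V(x)$ is a constant subspace $V$.

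### 8.2. A leaf has positive measure

For a box $Q$, let $\bar\rho_Q$ be the normalized image of $\nu|_Q$ in $\mathbb R^2\otimes(H/V)$. Write $\bar x$ for the image of $x$. By Proposition 3.6(a), the class of $\alpha$ modulo $V$ is purely atomic given $(\omega,\beta)$, and symmetrically. Proposition 3.5 and (E2) give $\mathsf H([\bar x]_N)=o(N)$.

Let $B_n$ be the ball of radius $e^{-n}$ about $\bar x$. Then the mean of $-\log\bar\rho_Q(B_N)$ is $o(N)$. By telescoping, for each fixed $L$,
$$\frac1N\sum_{n=1}^N\int\log\frac{\bar\rho_Q(B_{n-L})}{\bar\rho_Q(B_{n+L})}\,d\bar\rho_Q(\bar x)\longrightarrow0. \tag{8.1}$$

Suppose that no $\bar\rho_Q$ has an atom. Assign measurably to each $x$ a box containing it, from a countable cover. Choose $n$ uniformly in $[1,N]$, and choose $\bar x'$ from the normalized restriction of $\bar\rho_Q$ to $B_n$. Let $\kappa_N(x)$ be the law of the direction of $\bar x'-\bar x$.

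Near a.e. $x$, an element $\gamma\in\Gamma$ acts on the coordinates $\bar x$ by a fixed invertible linear map. By (8.1), replacing the balls by their images under such a map changes $\kappa_N(x)$ by $o(1)$ in total variation, in probability. By the Besicovitch density theorem, the same is true when $\bar\rho_Q$ is replaced by the image of the restriction of $\nu$ to a smaller neighbourhood of $x$. Since $\gamma$ preserves $\nu$, we conclude that
$$\int\|\gamma\kappa_N(x)-\kappa_N(\gamma x)\|\,d\nu(x)\longrightarrow0.$$

Any limit of $\int\delta_x\otimes\kappa_N(x)\,d\nu$ is therefore a $\Gamma$-invariant probability measure on directions. The chords shrink, so these directions are tangent to the area one locus. This contradicts Lemma 3.1 with $W=V$.

Hence some $V$-leaf has positive measure. Its $\Gamma$-translates have the same measure, so there are finitely many. By ergodicity they carry $\nu$. By Proposition 3.6(b), $\nu$ is a constant multiple of the volume on each of them, and this volume is finite.

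Plaques through a fixed compact set have volume bounded below. So each of these leaves has only finitely many plaques near any point of $X$, and is closed. Thus $\nu$ is rel-linear. $\square$

## 9. Proof of Theorem 1.4

**Lemma 9.1.** *A weak-$*$ limit of $\Gamma$-invariant probability measures on $X$ is a probability measure.*

*Proof.* Let $\mathsf n(r)$ be the largest number of pairwise non-crossing saddle connections of length at most $r$ on $x$. It is bounded by a constant $D$.

We use the lemma on enlarging complexes of [KMS]; see also [EMas, §6]. It gives a constant $C$ with the following property. If $r$ is small, $r\le r'$ and $1\le\mathsf n(r)=\mathsf n(Cr')$, then some saddle connection of length at most $r$ is crossed by none of length at most $r'$. Indeed, a maximal family spans a complex of small area, which must have a boundary edge. A crossing of that edge would allow one more edge of length at most $Cr'$.

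Suppose that the shortest saddle connection of $x$ has length $\operatorname{sys}(x)<e^{-2n}$. For a saddle connection $s$, let $J(s)$ be the interval of $t\in[n,2n]$ such that $|s|\le e^{-t}$ and every saddle connection crossing $s$ is longer than $e^{-t}$.

Each $t$ belongs to at most $D$ of these intervals. So only $O(\sqrt n)$ of them are longer than $\sqrt n/2$. The function $\mathsf n(e^{-t})$ is constant on some interval of length $n/D$. So some $J(s)$ has length at least $n/D-\log C$.

Give the direction of $s$ the weight $\max(|J(s)|-\sqrt n,0)$. Normalize to get a probability measure $\kappa_n(x)$ on $\mathbb P^1(\mathbb R)$. A fixed $\gamma$ changes each $|J(s)|$ by $O(1)$. Hence
$$\|\gamma\kappa_n(x)-\kappa_n(\gamma x)\|=O(n^{-1/2})$$
whenever both measures are defined.

Suppose that $\nu_j\to\nu_\infty$ with $\nu_\infty(X)=1-\delta<1$. Take a limit in $j$ of $\int_{\operatorname{sys}<e^{-2n}}\kappa_n\,d\nu_j$. It has mass at least $\delta$, and it is $\gamma$-invariant up to an error
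$$O(n^{-1/2})+\nu_\infty\{\|\gamma\|^{-1}\le e^{2n}\operatorname{sys}\le\|\gamma\|\}.$$
This error tends to zero with $n$. We obtain a non-zero finite $\Gamma$-invariant measure on $\mathbb P^1(\mathbb R)$, contradicting (A1). $\square$

**Lemma 9.2.** *Let $\nu'$ be an ergodic $\Gamma$-invariant probability measure with support $Y$. Suppose that ergodic $\Gamma$-invariant probability measures $\nu_j$ converge to $\nu_\infty\ge c\nu'$, with $c>0$. Then $\nu_j(Y)=1$ for all large $j$.*

*Proof.* Otherwise $\nu_j(Y)=0$ along a subsequence, by ergodicity. Remove from $X$ the self-intersection locus of $Y$, if there is one. By Theorem 1.3, what remains of $Y$ is a closed invariant submanifold. If it is also open, we already have a contradiction.

If not, perform the real blow-up along it. The blow-down map is proper, and the action of $\Gamma$ lifts continuously. The measures $\nu_j$ lift to invariant measures. A limit of these lifts gives positive mass to the projectivized normal bundle of $Y$. This contradicts Lemma 3.1. $\square$

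We now prove the theorem. By Theorem 1.3, each ergodic measure is in the Lebesgue class of its support. So two ergodic measures whose supports are nested and have equal dimension coincide.

Suppose that there are uncountably many ergodic measures. Then uncountably many have supports of the same dimension. The weak-$*$ topology is second countable, so one of these is a limit of others. Lemma 9.2 makes them eventually equal to the limit, which is a contradiction.

Finally, let ergodic measures $\nu_j$ converge to $\nu_\infty$. By Lemma 9.1 and countability, $\nu_\infty$ is a countable convex combination of ergodic probability measures. Choose a component $\nu'$ whose support $Y$ has the smallest dimension. By Lemma 9.2, $\operatorname{supp}\nu_j\subset Y$ for large $j$. Every component of $\nu_\infty$ is then supported in $Y$, and equals $\nu'$ by minimality. So $\nu_\infty=\nu'$. $\square$
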